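\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\NS}{\mathbb{S}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Leg}{\operatorname{Leg}}
\newcommand{\Tr}{\operatorname{Tr}^{\mathrm{fr}}}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\tb}{\operatorname{tb}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\slk}{\operatorname{sl}}

\begin{document}

\title{Negative stabilization beyond the genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Legendrian knot of genus $g$ with $\tb\leq-2$ and $\rot<-2g$, in any contact $3$-manifold, has a weakly contractible space of negative destabilizations. A similar statement holds for null-homologous links. As an application, the transverse push-off is a weak homotopy equivalence, in an explicit range, from Legendrian links to framed transverse links. This makes the Epstein--Fuchs--Meyer theorem effective for families of every dimension.
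\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}
Transverse knots are usually classified by way of Legendrian knots. The link between the two is a theorem of Epstein, Fuchs and Meyer \cite{EFM}, extended to all contact $3$-manifolds by Etnyre and Honda \cite{EH}: two Legendrian knots have transversely isotopic push-offs if and only if they become Legendrian isotopic after some negative stabilizations. The theorem does not say how many are needed. To distinguish two transverse knots by this route, one has to distinguish infinitely many pairs of Legendrian knots (see for instance \cite{ENV}). This raises two questions.
\begin{enumerate}
\item Is the number of stabilizations bounded in terms of the classical invariants and the genus?
\item Does one number work for families of all dimensions, so that a space of transverse knots can be replaced by a single space of Legendrian knots?
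\end{enumerate}

The closest earlier result is due to Etnyre \cite{Et}. He gave a criterion for the \emph{existence} of a destabilization in terms of the rotation number and the genus. He deduced that a transverse knot of genus $g$ in a tight manifold has a Legendrian approximation with $\rot=1-2g$. In the standard $\NS^3$, this and the finiteness theorem of \cite{CGH} force negative stabilization to be eventually injective on isotopy classes, but the argument does not say when. Also in $\NS^3$, Dynnikov and Prasolov \cite{DP} proved that transverse isotopy is decidable. For families, Farias and Fern\'andez \cite{FF} showed that stabilization is a weak homotopy equivalence in the complement of a fixed overtwisted disk, and Fern\'andez \cite{Fe} proved an $h$-principle for strongly loose Legendrians. These two results rely on overtwistedness. To our knowledge, both questions were open, even in the standard $\NS^3$.

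We answer both affirmatively for null-homologous links in every contact $3$-manifold. The method is the \emph{bypass in the middle} of \cite{FF}.

\subsection{Main result}
Throughout, $(M,\xi)$ is a cooriented contact $3$-manifold without boundary, not necessarily compact or tight. Links are parametrized and have $p$ ordered components, and Seifert surfaces are connected. We write $\Leg(M,\xi)$ for the space of Legendrian links.

Let $\Sigma$ be a Seifert surface of $L=L_1\cup\dots\cup L_p\in\Leg(M,\xi)$. We denote by $\tw_i(L,\Sigma)$ the twisting of $\xi$ along $L_i$ relative to $\Sigma$, so that $\tb(L)=\sum_i\tw_i(L,\Sigma)$. The \emph{defect} of the Bennequin inequality is
\[
\delta(L,\Sigma)=-\chi(\Sigma)-\tb(L)+\rot(L,\Sigma),
\]
and we put $\delta^+=\max(\delta,0)$. The defect is even, is unchanged by negative stabilization, and is non-negative if $\xi$ is tight.

Negative stabilization of the $j$-th component defines a map $S_j$ from $\Leg(M,\xi)$ to itself, written $S_-$ for knots (see Section~\ref{ss:nbhd}). We call its homotopy fiber over $L$ the \emph{space of negative destabilizations} of $L$ along $L_j$.

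\begin{theorem}[Unique destabilization]\label{thm:main}
Let $L$ be a Legendrian link with a Seifert surface $\Sigma$ such that
\[
\tw_i(L,\Sigma)\leq-1\ \text{ for all } i,\qquad \tw_j(L,\Sigma)\leq-2-\delta^+(L,\Sigma).
\]
Then the space of negative destabilizations of $L$ along $L_j$ is weakly contractible.
\end{theorem}

For a knot with a Seifert surface of genus $g$, the hypothesis reads $\tb\leq-2$ and $\rot\leq-2g-1$. Thus
\[
S_-:\{\tb\leq-1,\ \rot\leq-2g\}\longrightarrow\{\tb\leq-2,\ \rot\leq-2g-1\}
\]
is a weak homotopy equivalence. Reversing orientations gives the corresponding statement for positive stabilization.

\begin{remark}
For knots in a tight manifold, the condition on $\tb$ follows from the one on $\rot$ by the Bennequin inequality. In general some such condition is needed. The non-loose unknots in $\NS^3$ have $(\tb,\rot)=(m,\pm(m-1))$, $m\geq1$ \cite{EF}. A destabilization of a non-loose knot is non-loose, so those with $\rot=1-m<0$ are not negative stabilizations.
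\end{remark}

\begin{remark}
If a knot as in the theorem has $\delta<0$, its exterior is strongly overtwisted and falls under the $h$-principle of \cite{Fe}. The case of interest is $\delta\geq0$, which includes all tight manifolds.
\end{remark}

In \cite{FF}, a family of bypasses is contracted by means of one bypass disjoint from the whole family. Such a bypass need not exist here. We find one only locally in the parameter, on a Seifert surface, and its attaching arc changes from place to place. The main work is to show that finitely many disjoint bypasses of the same sign, with different attaching arcs, still determine a destabilization up to contractible choice. The way we patch local choices follows the microfibration arguments of \cite{FMP1,FF}; for one-parameter families it is a form of Colin's isotopy discretization \cite{Co}.

\subsection{Applications to transverse links}
A \emph{framed transverse link} is a positively transverse link $T$ together with a nowhere vanishing section of $\xi$ along $T$. Let $\Tr(M,\xi)$ be the space of these. Given a Seifert surface $\Sigma$, the framing has twisting numbers $\tw_i$ relative to $\Sigma$, and we put $\delta=-\chi(\Sigma)-\slk(T,\Sigma)$. The positive push-off, equipped with the contact framing of the Legendrian link, defines a map
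\[
P:\Leg(M,\xi)\longrightarrow\Tr(M,\xi)
\]
that preserves $\delta$ and all the $\tw_i$.

We call a Legendrian or framed transverse link \emph{stable} if it has a Seifert surface for which $\tw_i\leq-1-\delta^+$ for every $i$. For a Legendrian knot, this means $\tb\leq-1$ and $\rot\leq-2g$.

\begin{theorem}\label{thm:transverse}
If $\mathcal T$ is a path component of $\Tr(M,\xi)$ consisting of stable links, then $P:P^{-1}(\mathcal T)\to\mathcal T$ is a weak homotopy equivalence.
\end{theorem}

Every null-homologous transverse link has stable framings, so the theorem applies to all of them. For knots, it says that a stable component of $\Leg(M,\xi)$ is, up to weak equivalence, a circle bundle over the corresponding component of the space of transverse knots. It also gives a bound that is uniform over all families.

\begin{corollary}\label{cor:families}
Let $K$ be a finite connected CW complex, and let $f_0,f_1:K\to\Leg(M,\xi)$ be families of knots such that $P\circ f_0$ and $P\circ f_1$ are homotopic. Suppose that a member $L$ of the first family has a Seifert surface $\Sigma$ of genus $g$. Then $S_-^m\circ f_0$ and $S_-^m\circ f_1$ are homotopic for
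\[
m=\max\{0,\ \tb(L)+1,\ \rot(L,\Sigma)+2g\}.
\]
\end{corollary}

For isotopy classes in tight manifolds, the bound on the rotation number can be improved by one, and no further.

\begin{corollary}\label{cor:sharp}
Let $(M,\xi)$ be tight with torsion Euler class, and let $\mathcal K$ be a null-homologous knot type of genus $g$. For $a\leq-1$ and $r\leq1-2g$, the push-off is a bijection from the Legendrian isotopy classes in $\mathcal K$ with $(\tb,\rot)=(a,r)$ to the transverse isotopy classes in $\mathcal K$ with $\slk=a-r$. For every $g\geq1$, the bound on $r$ is optimal in the standard $\NS^3$.
\end{corollary}

The surjectivity in Corollary~\ref{cor:sharp} is due to Etnyre \cite{Et}; the new part is injectivity. It follows that $\mathcal K$ is transversely simple if and only if its Legendrian representatives with $\rot=-2g$ are determined by $\tb$. Moreover, by Theorem~\ref{thm:main}, every component of the space of Legendrian representatives of $\mathcal K$ is weakly equivalent to one in the strip $|\rot|\leq2g$.

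\subsection{Outline}
Section~\ref{sec:prelim} collects the background and identifies spaces of destabilizations with spaces of bypasses. Section~\ref{sec:main} contains a gluing principle, the local model, and the proof of Theorem~\ref{thm:main}. The applications are proved in Section~\ref{sec:apps}.

\section{Preliminaries}\label{sec:prelim}

We recall what we need about convex surfaces in \ref{ss:convex}, about bypasses in \ref{ss:bypass}, and about standard neighborhoods in \ref{ss:nbhd}. In \ref{ss:seifert} we fix the notation used in the proofs. General references are \cite{Ge,Ho}. A compact family of germs always means a family defined on a common neighborhood, and all families are taken to be smooth.

\subsection{Convex surface theory}\label{ss:convex}
We use freely Giroux's genericity and flexibility theorems \cite{Gi}, in the versions for surfaces with Legendrian boundary \cite{Ho}. We also use Giroux's criterion: if a convex surface other than a sphere has a contractible closed dividing curve, then each of its neighborhoods contains an overtwisted disk.

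Let $\Sigma$ be convex with Legendrian boundary. Its dividing set splits it into regions $R_+$ and $R_-$. By Kanda's formulas \cite{Ka}, the $i$-th boundary component meets the dividing set in $-2\tw_i$ points, and
\[
\rot(\partial\Sigma,\Sigma)=\chi(R_+)-\chi(R_-).
\]
A \emph{negative half-disk} is a component of $R_-$ that is a disk bounded by one dividing arc and one arc of $\partial\Sigma$. Counts like the following underlie the known destabilization criteria; compare \cite{Et}.

\begin{lemma}\label{lem:count}
Suppose that all $\tw_i\leq-1$ and that $\Sigma$ has no contractible closed dividing curve. Then $\delta=\delta(\partial\Sigma,\Sigma)\geq0$, and all but at most $\delta$ of the arcs of $R_-\cap\partial\Sigma$ lie in negative half-disks.
\end{lemma}

\begin{proof}
Let $\nu=-\tb(\partial\Sigma)$ be the number of dividing arcs. For a component $Q$ of $R_-$, let $c(Q)$ be the number of arcs of $Q\cap\partial\Sigma$, so that $\sum c(Q)=\nu$. Since $\chi(R_+)+\chi(R_-)=\chi(\Sigma)+\nu$, Kanda's formula gives
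\[
\delta=2\nu-2\chi(R_-)=\sum_Q2\bigl(c(Q)-\chi(Q)\bigr).
\]
A half-disk contributes $0$. No component is a disk with $c=0$. Hence every other component has $c(Q)\geq2\chi(Q)$, and contributes at least $c(Q)$.
\end{proof}

\subsection{Spaces of bypasses}\label{ss:bypass}
Let $W$ be a contact $3$-manifold with boundary. An \emph{attaching arc} is a Legendrian arc $\gamma$ in a convex part of $\partial W$ that meets the dividing set transversally, at its endpoints and at one interior point.

For each attaching arc, we fix a model bypass half-disk $D$ attached along $\gamma$, together with its contact germ, extending the germ of $W$ near $\gamma$. Given $U\subseteq W$ containing a neighborhood of $\gamma$, let $\B_\gamma(U)$ be the space of germs along $D$ of contact embeddings into $U$ that agree with the inclusion near $\gamma$ and send $D\setminus\gamma$ into the interior of $W$. We call its elements \emph{bypasses along $\gamma$} and often identify them with their images.

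A characteristic foliation determines the contact germ up to contractible choice, so these are weakly equivalent to the spaces studied in \cite{FF}. Recall that $\gamma$ is \emph{trivial} if attaching a bypass along it does not change the isotopy class of the dividing set.

\begin{theorem}[{\cite[Theorem 3.1 and Corollary 1.4]{FF}}]\label{thm:FF}
Let $W$ be compact and connected, and let $\gamma\subset\partial W$ be an attaching arc.
\begin{enumerate}[label=(\roman*)]
\item If $W$ is a tight ball with convex boundary and $\gamma$ is trivial, then $\B_\gamma(W)$ is weakly contractible.
\item If $\Delta$ is an overtwisted disk in the interior of $W$, then $\B_\gamma(W\setminus\Delta)$ is weakly contractible.
\end{enumerate}
\end{theorem}

Both statements can also be obtained from Gray stability. The smooth embeddings of a thickened half-disk, fixed near $\gamma$, form a contractible space. So the bypass space is the homotopy fiber of the inclusion of the contact structures that agree with the model near a fixed half-disk into all contact structures, relative to $\partial W$ and $\Delta$. One then applies \cite{EM} for (i) and \cite{El} for (ii).

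\subsection{Standard neighborhoods and destabilizations}\label{ss:nbhd}
A \emph{standard neighborhood} is a tight solid torus $N$ whose boundary is convex with two longitudinal dividing curves. It is determined by its boundary foliation \cite{Ho}. By Giroux flexibility, it is contactomorphic to a neighborhood of the zero section of $J^1\NS^1$ that is star-shaped for the fiberwise dilations. We call the zero section the \emph{core} of $N$.

For a compact subset $X$ of a contact manifold, let $\Emb(X)$ be the space of germs along $X$ of contact embeddings into $(M,\xi)$. Restriction maps between these spaces are Serre fibrations, by the contact isotopy extension theorem. The dilations and the parametric Legendrian neighborhood theorem show that restriction to the core,
\[
\Emb(N)\longrightarrow\Leg(M,\xi),
\]
is a weak homotopy equivalence. Restriction to any other Legendrian or framed transverse knot in $N$ then defines a \emph{satellite map} on $\Leg(M,\xi)$, as in \cite{FMP2}. Up to homotopy, it depends only on the isotopy class of that knot in $N$. The maps $S_-$ and $P$ are the satellite maps given by the negative stabilization and by the framed push-off of the core. For links we use one solid torus for each component.

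An attaching arc $\gamma\subset\partial N$ is \emph{negative} if attaching a bypass along it, from the outside, produces a standard neighborhood in which the core of $N$ is the negative stabilization of the new core. By Giroux flexibility, this property depends only on the diffeomorphism type of $N$ together with its oriented core, its signed dividing set and $\gamma$.

\begin{lemma}\label{lem:fiber}
Let $N(L)=N_1\cup\dots\cup N_p$ be a standard neighborhood of $L$, let $E$ be the closure of its complement, and let $\gamma\subset\partial N_j$ be a negative arc. Then $\B_\gamma(E)$ is weakly equivalent to the homotopy fiber of $S_j$ over $L$.
\end{lemma}

\begin{proof}
The space $\B_\gamma(E)$ is the fiber of the fibration
\[
\Emb(N(L)\cup D)\longrightarrow\Emb(N(L))
\]
over the inclusion. In the model, $N_j\cup D$ has a basis of nested standard neighborhoods, each obtained from the next by adding an invariant collar. Hence the total space is weakly equivalent to $\Leg(M,\xi)$, by restriction to the destabilized core. Under this equivalence, the fibration is the satellite map $S_j$.
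\end{proof}

\subsection{Bypasses on Seifert surfaces}\label{ss:seifert}
Let $L$ have a Seifert surface $\Sigma$ with all $\tw_i\leq-1$ and with $n:=-\tw_j\geq2$. Put $N=N_j$ and $\delta=\delta(L,\Sigma)$, and let $\Gamma$ be the dividing set of $\partial N$. By Giroux flexibility, we can choose $N$ and coordinates $(x,t)\in\R/n\Z\times\R/4\Z$ on $\partial N$ with the following properties.
\begin{itemize}
\item For $t\in[-1,1]$, the circle $\lambda_t=\R/n\Z\times\{t\}$ is a Legendrian ruling curve of the Seifert slope. It meets $\Gamma$ at the points $x\in\frac12\Z$.
\item The circles $x\in\frac14+\frac12\Z$ are Legendrian meridians, each meeting $\Gamma$ twice.
\end{itemize}
We take the other tori $\partial N_i$ to be ruled by curves of the Seifert slope. From now on $\Sigma$ denotes the part of the Seifert surface in the exterior $E$. We thicken it to $\Sigma\times[-1,1]\subset E$, with each $\Sigma\times\{t\}$ in standard form near its boundary. This boundary consists of $\lambda_t$ and of ruling curves on the other tori, and is Legendrian isotopic to $L$.

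The points of $\lambda_t\cap\Gamma$ are singularities of $\Sigma\times\{t\}$ of alternating signs. Choose the origin of $x$ so that the negative ones are those with $x\in\frac12+\Z$, and put
\[
\gamma_{i,t}=[i-1,i]\times\{t\}\quad(1\leq i\leq n),\qquad\gamma=\gamma_{1,0}.
\]
We call $i$ the \emph{index} and $t$ the \emph{level} of the arc. These arcs are negative: bypasses along them are destabilizing \cite{EH}, and cutting off a negative half-disk raises $\rot$ by one. We will also use the rectangle and the annulus
\[
R=[-\tfrac14,\tfrac54]\times[-1,1],\qquad A=[-\tfrac14,n-\tfrac34]\times\R/4\Z .
\]
Both have Legendrian boundary. The rectangle contains the arcs of index $1$, and the annulus contains those of index at most $n-1$.

A \emph{slab} is an open subset of $E$ of the form $\varphi(\Sigma\times J)$, where $J\subset(-1,1)$ is a non-empty open interval and $\varphi$ is a diffeomorphism of $E$ that is the identity near $\partial E$.

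\begin{lemma}\label{lem:slab}
For every slab $\varphi(\Sigma\times J)$ and every $t\in J$, at least one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item The slab contains a connected convex surface with boundary $\partial\Sigma\times\{t\}$ that has a contractible closed dividing curve.
\item We have $\delta\geq0$, and for at least $n-\delta$ indices $i$ the slab contains a bypass along $\gamma_{i,t}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Perturb $\varphi(\Sigma\times\{t\})$, away from its boundary, to a convex surface $\Sigma'$ in the slab. If (i) fails, Lemma~\ref{lem:count} gives $\delta\geq0$ and at least $n-\delta$ negative half-disks along $\lambda_t$. Each of them contains the midpoint of one arc $\gamma_{i,t}$.

Join the endpoints of $\gamma_{i,t}$ by an arc in $R_+$ parallel to the dividing arc of the half-disk. This arc is non-isolating, because $n\geq2$. Giroux flexibility then turns the disk that it cuts off into the model bypass, inside an arbitrarily small neighborhood of $\Sigma'$ \cite{Ho}.
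\end{proof}

\section{The unique destabilization theorem}\label{sec:main}

We keep the notation of \ref{ss:seifert}. By Lemma~\ref{lem:fiber}, we have to show that $\B_\gamma(E)$ is weakly contractible. The two ingredients are a gluing principle (Proposition~\ref{prop:glue}) and a local model (Theorem~\ref{thm:local}). The gluing principle is used twice: to prove the local model, and then to deduce Theorem~\ref{thm:main} from it.

\subsection{Gluing bypasses in the middle}
A \emph{piece of level $t$} is a compact subset of $E$ whose intersection with $\partial E$ is a non-empty subset of $\partial\Sigma\times\{t\}$. A \emph{system} is a non-empty finite set $\sigma$ of pairwise disjoint pieces with distinct levels. We also write $\sigma$ for the union of its pieces.

\begin{proposition}\label{prop:glue}
Let $Y\subset\partial N$ be a compact set containing $\gamma$, and let $\mathcal P$ be a collection of pieces that includes all bypasses along $\gamma$. Suppose that:
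\begin{enumerate}[label=(P\arabic*)]
\item every slab contains a member of $\mathcal P$;
\item for every system $\sigma\subset\mathcal P$, the set $Y\cup\sigma$ has arbitrarily small open neighborhoods $U\subset E$ with $\B_\gamma(U)$ weakly contractible.
\end{enumerate}
Then $\B_\gamma(E)$ is weakly contractible.
\end{proposition}

\begin{proof}
The space is non-empty by (P1) and (P2). Let $b_z\in\B_\gamma(E)$, $z\in\NS^k$, be a family. We will extend it over a disk.

\emph{Step 1: moving the Seifert surface off the family.}
All the $b_z$ agree near $\gamma$. Choose an isotopy of embeddings $\rho_s:D\to D$, $s\in[0,1]$, fixed near $\gamma$ and constant for small $s$, with $\rho_1=\mathrm{id}$. We take $\rho_0(D)$ so close to $\gamma$ that $b_z\circ\rho_0$ is independent of $z$ and misses $\Sigma\times[\frac12,1]$. In polar coordinates, the maps $b_z\circ\rho_s$ form a family of smooth embeddings parametrized by $\D^{k+1}$. The isotopy extension theorem gives diffeomorphisms $\varphi_z$ of $E$, $z\in\D^{k+1}$, equal to the identity near $\partial E$, such that
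\[
\varphi_z(\Sigma\times[\tfrac12,1])\cap b_z=\emptyset\qquad\text{for }z\in\NS^k.
\]

\emph{Step 2: choosing pieces.}
Fix disjoint open intervals $J_0,\dots,J_{k+1}\subset(\frac12,1)$. By (P1), for each $z\in\D^{k+1}$ and each $c\in\{0,\dots,k+1\}$, there is a member $Q_{z,c}$ of $\mathcal P$ in $\varphi_z(\Sigma\times J_c)$. Since pieces are compact, $z$ has a neighborhood $G_z$ such that
\[
Q_{z,c}\subset\varphi_w(\Sigma\times J_c)\qquad\text{for all }w\in G_z\text{ and all }c.
\]
Take the barycentric subdivision of a triangulation of $\D^{k+1}$, so fine that the closed star of each vertex $v$ lies in some $G_{z(v)}$. Let $c(v)$ be the dimension of the simplex whose barycenter is $v$, and put $Q_v=Q_{z(v),c(v)}$.

The vertices of a simplex $\tau$ have distinct values of $c$. For $w\in\tau$, their pieces therefore lie in the disjoint slabs $\varphi_w(\Sigma\times J_{c(v)})$. So $\sigma_\tau=\{Q_v:v\in\tau\}$ is a system. If $\tau\subset\NS^k$, then $\sigma_\tau\cup\{b_w\}$ is also a system for every $w\in\tau$, by Step 1.

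\emph{Step 3: choosing neighborhoods.}
Attach a collar $\NS^k\times[0,1]$ to $\D^{k+1}$ along $\NS^k\times\{0\}$. Our cells are the simplices $\tau$ of $\D^{k+1}$ and the prisms $\tau\times[0,1]$ with $\tau\subset\NS^k$. To a cell $e$ and a point $z$ of its simplex $\tau$ we associate the compact set
\[
K_e(z)=\begin{cases}Y\cup\sigma_\tau&\text{if }e=\tau,\\ Y\cup\sigma_\tau\cup b_z&\text{if }e=\tau\times[0,1].\end{cases}
\]
Fix $z_e\in\tau$. By contact isotopy extension, there are contactomorphisms $\psi^e_z$ of $E$, $z\in\tau$, equal to the identity near $\partial E$, with $K_e(z)=\psi_z^e(K_e(z_e))$. For a simplex we take them to be the identity.

Using (P2), choose an open neighborhood $U_e$ of $K_e(z_e)$ with $\B_\gamma(U_e)$ weakly contractible, and put $U_e(z)=\psi^e_z(U_e)$. We make these choices in order of decreasing dimension of $e$. Whenever $e'$ is a face of $e$, we have $K_{e'}(z)\subset K_e(z)$. By compactness, we can thus take $U_{e'}$ so small that $U_{e'}(z)\subset U_e(z)$ for all $z$ in the simplex of $e'$.

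\emph{Step 4: extending the family.}
We construct a map $f$ from the collared disk to $\B_\gamma(E)$ that equals $b_z$ on $\NS^k\times\{1\}$ and takes values in $\B_\gamma(U_e(z))$ on each cell $e$. We proceed in order of increasing dimension. By Step 3, the values already defined on $\partial e$ lie in $\B_\gamma(U_e(z))$. Composing with $(\psi^e_z)^{-1}$ gives a map $\partial e\to\B_\gamma(U_e)$, and this map extends over $e$. The resulting $f$ is a null-homotopy of the family.
\end{proof}

\subsection{The local model}
Let $Y$ be $R$ or $A$, and let $\sigma$ be a system of bypasses attached along arcs in $Y$. A \emph{convex neighborhood} of $Y\cup\sigma$ is a regular neighborhood $W\subset E$ whose boundary has been smoothed and then made convex by a generic perturbation away from $\partial E$. There are arbitrarily small ones. Since $\partial Y$ is Legendrian, the dividing set of $\partial W$ can be taken to agree with $\Gamma$ on $Y$. The set $Y\cup\sigma$ collapses to $Y$, so $W$ is a ball if $Y=R$, and a solid torus if $Y=A$.

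\begin{theorem}\label{thm:local}
Let $\sigma$ be a system of bypasses along arcs $\gamma_{i,t}$ with $1\leq i\leq n-1$. Then $\B_\gamma(W)$ is weakly contractible for every sufficiently small convex neighborhood $W$ of $A\cup\sigma$.
\end{theorem}

We reduce this to a special case of Theorem~\ref{thm:main}. Call a Legendrian unknot in the standard $\NS^3$ \emph{extremal} if $\tb-\rot=-1$, that is, if its defect with respect to a disk is zero.

\begin{lemma}\label{lem:unknot}
An extremal unknot with $\tb\leq-2$ has a weakly contractible space of negative destabilizations.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
\emph{Step 1: embedding in $\NS^3$.}
Let $O$ be an extremal unknot with $\tb(O)=-n$. Embed $N$ in $\NS^3$ as a standard neighborhood of $O$, respecting the orientation of the core. The curves $\lambda_t$ become Seifert longitudes of $O$.

Apply Lemma~\ref{lem:slab} to $O$. Since $\NS^3$ is tight and the defect is zero, every slab contains bypasses of all indices at each of its levels. Using disjoint slabs, we find disjoint bypasses in $\NS^3$ along the attaching arcs of $\sigma$. These are embeddings of the same model germs as the members of $\sigma$. Hence the embedding of $N$ extends to a contact embedding of a neighborhood of $N\cup\sigma$. We take $W$ inside this neighborhood and regard it as a subset of $\NS^3$.

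\emph{Step 2: $W$ is the exterior of a Legendrian unknot.}
The core of the solid torus $W$ is a meridian of $O$. So the closure $N'$ of $\NS^3\setminus W$ is a solid torus containing $N$, with $O$ as a smooth core. Its boundary is convex and contains $A$.

By tightness, the dividing curves of $\partial N'$ are neither contractible nor meridional. They meet a component of $\partial A$, which is a meridian, in exactly two points. They are therefore two longitudes, and $N'$ is a standard neighborhood of a Legendrian unknot $O'$. We orient $O'$ like $O$.

In both $\partial N$ and $\partial N'$, the annulus complementary to $A$ is divided by two spanning arcs. Thus the identity of $A$ extends to a diffeomorphism $N\to N'$ that matches the signed dividing sets and the orientations of the cores. In particular, the arcs $\gamma_{i,t}\subset A$ are negative for $N'$. By Lemma~\ref{lem:fiber}, $\B_\gamma(W)$ is the space of negative destabilizations of $O'$, up to weak equivalence.

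\emph{Step 3: $O'$ is extremal and $\tb(O')\leq-2$.}
Embed $N'$ in $\NS^3$ again, this time as a standard neighborhood of the unknot with $\tb=-1$. The image of $O$ is an unknot with
\[
\tb=-1+\tb(O)-\tb(O'),\qquad\rot=\rot(O)-\rot(O').
\]
Bennequin's inequality $\tb-\rot\leq-1$ \cite{Be}, applied to this unknot and to $O'$, gives
\[
-1=\tb(O)-\rot(O)\leq\tb(O')-\rot(O')\leq-1.
\]
So $O'$ is extremal. Any member of $\sigma$ is a bypass in $W$ along a negative arc of $\partial N'$. Hence $O'$ destabilizes, and $\tb(O')\leq-2$. The theorem now follows from Lemma~\ref{lem:unknot}.
\end{proof}

It remains to prove the lemma. For an extremal unknot, all pieces can be chosen with the same index, which is the situation considered in \cite{FF}.

\begin{proof}[Proof of Lemma~\ref{lem:unknot}]
Use the notation of \ref{ss:seifert} for the unknot and a Seifert disk. We apply Proposition~\ref{prop:glue} with $Y=R$, taking $\mathcal P$ to consist of all bypasses along arcs of index $1$. Since $\NS^3$ is tight and $\delta=0$, Lemma~\ref{lem:slab} gives (P1).

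Let $\sigma\subset\mathcal P$ be a system, and let $W$ be a convex neighborhood of $R\cup\sigma$. It is a tight ball. The attaching arc of a member of $\sigma$ is trivial for $\partial W$, since otherwise the bypass would produce a convex sphere with disconnected dividing set. That arc is parallel to $\gamma$ in $R$, so $\gamma$ is trivial too. By Theorem~\ref{thm:FF}(i), $\B_\gamma(W)$ is weakly contractible, which gives (P2). We conclude by Lemma~\ref{lem:fiber}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
The hypothesis says that $n\geq\delta^++2$. We apply Proposition~\ref{prop:glue} with $Y=A$. The collection $\mathcal P$ consists of
\begin{enumerate}[label=(\alph*)]
\item all bypasses along arcs $\gamma_{i,t}$ with $1\leq i\leq n-1$, and
\item all connected convex surfaces as in Lemma~\ref{lem:slab}(i).
\end{enumerate}
By Lemma~\ref{lem:slab}, every slab contains either a piece of type (b) or bypasses of at least two different indices. In the second case, one of these indices is not $n$. This proves (P1).

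Let $\sigma\subset\mathcal P$ be a system. If all its pieces have type (a), then (P2) is Theorem~\ref{thm:local}. Otherwise, $\sigma$ contains a surface $\Sigma'$ of type (b). The set $A\cup\sigma$ is connected, so it has arbitrarily small compact connected neighborhoods $W\subset E$. A nearby parallel copy of $\Sigma'$, in an invariant neighborhood, also has a contractible closed dividing curve. By Giroux's criterion, the interior of $W$ contains an overtwisted disk $\Delta$ disjoint from $A\cup\sigma$. Then $W\setminus\Delta$ is a neighborhood of $A\cup\sigma$, and $\B_\gamma(W\setminus\Delta)$ is weakly contractible by Theorem~\ref{thm:FF}(ii). This proves (P2).

Hence $\B_\gamma(E)$ is weakly contractible, and the theorem follows from Lemma~\ref{lem:fiber}. \qed

\section{Applications to transverse links}\label{sec:apps}

\subsection{Proof of Theorem \ref{thm:transverse}}
We use the model from the proof of the Epstein--Fuchs--Meyer theorem in \cite{EH}. Consider $\NS^1\times\R^2$ with the tight contact structure $\ker(d\theta+r^2d\phi)$, and the transverse circle $C=\{r=0\}$.

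For $m\geq1$, the torus $r^2=1/m$ is foliated by the closed Legendrian curves $\phi=-m\theta+\text{const}$. A small perturbation makes it convex with two dividing curves, and it then bounds a standard neighborhood $V_m$. We obtain solid tori $V_1\supset V_2\supset\cdots$ forming a basis of neighborhoods of $C$. Let $\ell_m$ be the core of $V_m$. The circle $C$ is the positive push-off of $\ell_m$, up to transverse isotopy in $V_m$. The knot $\ell_{m+1}$ is the negative stabilization of $\ell_m$, up to Legendrian isotopy in $V_m$.

Frame $C$ so that it is isotopic in $V_1$ to the framed push-off of $\ell_1$. Let $\mathcal E_m$ be the space of contact embeddings of $p$ disjoint copies of $V_m$. Restriction gives maps
\[
\mathcal E_1\longrightarrow\mathcal E_2\longrightarrow\cdots,\qquad q_m:\mathcal E_m\longrightarrow\Tr(M,\xi),
\]
and the $q_m$ are compatible with the sequence. By \ref{ss:nbhd}, each $\mathcal E_m$ is weakly equivalent to $\Leg(M,\xi)$. Under these equivalences, $q_1$ is $P$, and each map in the sequence is $S_p\circ\dots\circ S_1$.

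The direct limit of the $\mathcal E_m$ is the space of germs of contact embeddings along $p$ copies of $C$. By the parametric neighborhood theorem for transverse knots, restriction to the framed circles is a weak equivalence from this space to $\Tr(M,\xi)$. Putting $X_m=q_m^{-1}(\mathcal T)$, we conclude that the direct limit of the $X_m$ is weakly equivalent to $\mathcal T$.

Choose a link in $\mathcal T$ and a Seifert surface for it with twisting numbers $a_i\leq-1-\delta^+$. Every Legendrian link corresponding to a point of $X_m$ then has a Seifert surface with the same defect and with twisting numbers $a_i-(m-1)$. The map $X_m\to X_{m+1}$ is a composition of $p$ stabilization maps, each restricted to the full preimage of a union of components. Every link in the target of the $j$-th one satisfies $\tw_i\leq-1$ for all $i$, and
\[
\tw_j=a_j-m\leq-2-\delta^+.
\]
By Theorem~\ref{thm:main}, all these maps are weak equivalences. Hence so is $q_1:X_1\to\mathcal T$. \qed

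\subsection{Proof of Corollary \ref{cor:families}}
Let $\kappa$ be the homeomorphism of $\Tr(M,\xi)$ that adds a negative twist to the framing. In a standard neighborhood, the push-offs of the core and of its negative stabilization are transversely isotopic, and their framings differ by a negative twist. So the satellite maps $P\circ S_-$ and $\kappa\circ P$ are homotopic.

It follows that $P\circ S_-^m\circ f_0$ and $P\circ S_-^m\circ f_1$ are homotopic. They take values in a single component $\mathcal T$, which is stable by the choice of $m$. A weak equivalence induces a bijection on homotopy classes of maps from $K$, so Theorem~\ref{thm:transverse} finishes the proof. \qed

\subsection{Proof of Corollary \ref{cor:sharp}}
On path components, the argument of Section~\ref{sec:main} gains one unit.

\begin{lemma}\label{lem:pi0}
Let $(M,\xi)$ be tight. Let $L$ be a Legendrian knot with a Seifert surface $\Sigma$ of genus $g$, such that $\tb(L)\leq-2$ and $\rot(L,\Sigma)\leq-2g$. Then $L$ is the negative stabilization of a knot that is unique up to Legendrian isotopy.
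\end{lemma}

\begin{proof}
In the notation of \ref{ss:seifert}, we have $n\geq2$, $\delta\geq0$, and
\[
n-\delta=\chi(\Sigma)-\rot(L,\Sigma)\geq1.
\]
If $n\geq\delta+2$, Theorem~\ref{thm:main} applies. Otherwise $n=\delta+1$, and since $\delta$ is even, $n\geq3$. By Lemma~\ref{lem:slab} and tightness, every slab contains a bypass along some arc $\gamma_{i,t}$, where now $i=n$ is allowed. In particular, $L$ is a negative stabilization.

By Lemma~\ref{lem:fiber}, any two negative destabilizations of $L$ are given, up to isotopy, by bypasses $b,b'\in\B_\gamma(E)$. Steps 1 and 2 of the proof of Proposition~\ref{prop:glue} use only (P1). Running them with $k=0$, we obtain bypasses
\[
b=Q_0,\ Q_1,\ \dots,\ Q_s=b'
\]
along arcs $\gamma_{i,t}$, such that consecutive ones form a system. It suffices to show that the two members of a system $\{Q,Q'\}$ give isotopic destabilizations.

Since $n\geq3$, some index is used by neither $Q$ nor $Q'$. After shifting the coordinate $x$ by an integer, we may assume that this index is $n$. Let $W$ be a small convex neighborhood of $A\cup Q\cup Q'$. Both attaching arcs can be slid along the dividing curves, within $A$, to $\gamma$. Bypass attachment is invariant under such slides, so there are two bypasses in $\B_\gamma(W)$ giving the same destabilizations as $Q$ and $Q'$. The space $\B_\gamma(W)$ is connected by Theorem~\ref{thm:local}, so these destabilizations are isotopic.
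\end{proof}

Since the Euler class is torsion, $\rot$ and $\slk$ do not depend on the Seifert surface, and we may use one of minimal genus. Let $\mathcal L(a,r)$ be the set of Legendrian isotopy classes in $\mathcal K$ with $(\tb,\rot)=(a,r)$. For $a\leq-1$ and $r\leq1-2g$, Lemma~\ref{lem:pi0} shows that
\[
S_-:\mathcal L(a,r)\longrightarrow\mathcal L(a-1,r-1)
\]
is a bijection. Knots with the invariants of the target are stable. By Theorem~\ref{thm:transverse}, the target is in bijection with the isotopy classes of framed transverse knots in $\mathcal K$ with $\slk=a-r$ and twisting $a-1$. The framings of a given twisting form a connected space, so the framing can be forgotten. Since $S_-$ does not change the transverse isotopy class of the push-off, the first assertion follows.

For optimality, let $\mathcal K$ be the negative $(2,2g+1)$ torus knot, which has genus $g$. By \cite{EH}, its maximal Thurston--Bennequin number is $-4g-2$, and this is attained by a knot with $\rot=1-2g$. The push-off of that knot has $\slk=-2g-3$. A Legendrian approximation of it with $\rot=2-2g$ would have $\tb=-4g-1$, which is impossible. So the push-off is not surjective for $(a,r)=(-4g-1,\,2-2g)$. \qed

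\begin{thebibliography}{99}

\bibitem{Be} D. Bennequin, \emph{Entrelacements et \'equations de Pfaff}, Ast\'erisque 107--108 (1983), 87--161.

\bibitem{Co} V. Colin, \emph{Chirurgies d'indice un et isotopies de sph\`eres dans les vari\'et\'es de contact tendues}, C. R. Acad. Sci. Paris S\'er. I 324 (1997), 659--663.

\bibitem{CGH} V. Colin, E. Giroux and K. Honda, \emph{Finitude homotopique et isotopique des structures de contact tendues}, Publ. Math. IH\'ES 109 (2009), 245--293.

\bibitem{DP} I. Dynnikov and M. Prasolov, \emph{An algorithm for comparing Legendrian knots}, arXiv:2309.05087.

\bibitem{El} Y. Eliashberg, \emph{Classification of overtwisted contact structures on $3$-manifolds}, Invent. Math. 98 (1989), 623--637.

\bibitem{EF} Y. Eliashberg and M. Fraser, \emph{Topologically trivial Legendrian knots}, J. Symplectic Geom. 7 (2009), 77--127.

\bibitem{EM} Y. Eliashberg and N. Mishachev, \emph{The space of tight contact structures on $\R^3$ is contractible}, arXiv:2108.09452.

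\bibitem{EFM} J. Epstein, D. Fuchs and M. Meyer, \emph{Chekanov--Eliashberg invariants and transverse approximations of Legendrian knots}, Pacific J. Math. 201 (2001), 89--106.

\bibitem{Et} J. B. Etnyre, \emph{Neighborhoods of transverse knots and destabilizations}, arXiv:2512.15651.

\bibitem{EH} J. B. Etnyre and K. Honda, \emph{Knots and contact geometry I: torus knots and the figure eight knot}, J. Symplectic Geom. 1 (2001), 63--120.

\bibitem{ENV} J. B. Etnyre, L. Ng and V. V\'ertesi, \emph{Legendrian and transverse twist knots}, J. Eur. Math. Soc. 15 (2013), 969--995.

\bibitem{FF} D. Farias and E. Fern\'andez, \emph{A bypass in the middle}, arXiv:2411.06467.

\bibitem{Fe} E. Fern\'andez, \emph{Strongly overtwisted contact $3$-manifolds}, arXiv:2402.08204.

\bibitem{FMP1} E. Fern\'andez, J. Mart\'inez-Aguinaga and F. Presas, \emph{The homotopy type of the contactomorphism groups of tight contact $3$-manifolds, part I}, arXiv:2012.14948.

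\bibitem{FMP2} E. Fern\'andez, J. Mart\'inez-Aguinaga and F. Presas, \emph{Parametric satellites and connected-sums in the space of Legendrian embeddings}, preprint.

\bibitem{Ge} H. Geiges, \emph{An introduction to contact topology}, Cambridge University Press, 2008.

\bibitem{Gi} E. Giroux, \emph{Convexit\'e en topologie de contact}, Comment. Math. Helv. 66 (1991), 637--677.

\bibitem{Ho} K. Honda, \emph{On the classification of tight contact structures I}, Geom. Topol. 4 (2000), 309--368.

\bibitem{Ka} Y. Kanda, \emph{On the Thurston--Bennequin invariant of Legendrian knots and non exactness of Bennequin's inequality}, Invent. Math. 133 (1998), 227--242.

\end{thebibliography}

\end{document}
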